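# Trace functions over the primes: the exponent 1/12

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a non-exceptional trace function modulo a prime $p$. We prove that $\sum_{q\le X}K(q)\ll X^{2/3}p^{1/4+\varepsilon}$ for $X\le p$, where $q$ runs over primes. At $X=p$ this saves $p^{1/12}$, where Fouvry, Kowalski and Michel saved $p^{1/48}$. It also improves the stronger bounds known in the special cases of Kloosterman sums and modular inverses. The main tool is a new trilinear estimate, proved by an elementary amplification over sublattices of $\mathbf Z^2$. For sheaves with non-solvable monodromy we also obtain weaker information for all $X\ge p^{2/3+\varepsilon}$.

## 1. Introduction

Throughout, $p$, $q$, $\ell$ denote primes, $e(x)=e^{2\pi ix}$, and $m\sim M$ means $M\le m<2M$.

As in [FKM1], $K:\mathbf F_p\to\mathbf C$ is the trace function of a geometrically isotypic Fourier sheaf $\mathcal F$ on $\mathbf A^1_{\mathbf F_p}$, pure of weight $0$. We always assume that $\mathcal F$ is *non-exceptional*: its geometrically irreducible component is not the tensor product of a Kummer sheaf and an Artin–Schreier sheaf. Examples are:

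- the normalized hyper-Kloosterman sums $\mathrm{Kl}_k(an;p)$, with $k\ge2$ and $p\nmid a$;
- $e(f(n)/p)$, for a rational function $f$ of bounded degree which is not a polynomial of degree $\le1$;
- $\chi(f(n))$, for $\chi$ of order $h\ge 2$ and $f$ of bounded degree not of the form $cT^kg(T)^h$.

### 1.1. Known results

Fouvry, Kowalski and Michel [FKM1, Theorem 1.5] proved
$$\sum_{q\le X}K(q)\ll X\Big(1+\frac pX\Big)^{1/12}p^{-1/48+\varepsilon},\qquad \sum_qK(q)V\Big(\frac qX\Big)\ll QX\Big(1+\frac pX\Big)^{1/6}p^{-1/24+\varepsilon}.\tag{1.1}$$
Here $V$ is smooth, supported in $[1/2,2]$, and $V^{(j)}\ll_jQ^j$ with $Q\ge1$. They proved the same bounds for sums against the Möbius function. To my knowledge (1.1) is still the best bound in the literature for general $K$ and $X\le p$. It is the one used, for example, in the recent paper [LZ].

Better bounds are known for particular $K$. In the following table $X\le p$, and factors $p^\varepsilon$ are omitted.

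| $K(n)$ | Bound for $\sum_{q\le X}K(q)$ | At $X=p$ | Source |
|---|---|---|---|
| general | $X^{11/12}p^{1/16}$ | $p^{1-1/48}$ | Fouvry–Kowalski–Michel [FKM1] |
| $e(f(n)/p)$ | $X^{25/32}p^{3/16}$ | $p^{1-1/32}$ | Fouvry–Michel [FM] |
| $\mathrm{Kl}_2(n;p)$ | $X^{7/9}p^{1/6}$ | $p^{1-1/18}$ | Blomer–Fouvry–Kowalski–Michel–Milićević [BFKMM] |
| $e(a\bar n/p)$ | $X^{15/16}+X^{2/3}p^{1/4}$ | $p^{1-1/16}$ | Garaev [G] |
| **general** | $X^{2/3}p^{1/4}$ | $p^{1-1/12}$ | **Theorem 1** |

For $\mathrm{Kl}_2$, the paper [BFKMM] also bounds the smoothed sum by $Q^{1/2}X^{2/3}p^{1/4+\varepsilon}$, using an identity special to that function.

For some special functions, such as $\chi(n+a)$ and $e(a\bar n/p)$, there are power savings for $X\ge p^{1/2+\varepsilon}$ [Kar, B]. For general $K$, Korolev and Shparlinski [KS] reach that range for the Möbius function, with a logarithmic saving, but not for the primes.

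### 1.2. New results

**Theorem 1.** *Let $2\le X\le p^{3/2}$ and $\varepsilon>0$. Uniformly in $\theta\in\mathbf R$,*
$$\Big|\sum_{q\le X}K(q)e(\theta q)\Big|+\Big|\sum_{n\le X}\mu(n)K(n)e(\theta n)\Big|\ll X^{2/3}(p+X)^{1/6}p^{1/12+\varepsilon}.$$
*If $V$ is as in (1.1) and $2X\le p^{3/2}$, then*
$$\sum_qK(q)V(q/X)\ll Q^{1/2}X^{2/3}(p+X)^{1/6}p^{1/12+\varepsilon}.$$
*The implied constants depend only on $\varepsilon$, on the constants in the bounds for $V$, and polynomially on the conductor of $\mathcal F$.*

For $X\le p$, put $\Delta=p^{3/4}/X$. Up to factors $p^\varepsilon$, the bounds (1.1) are $X\Delta^{1/12}$ and $QX\Delta^{1/6}$, while ours are $X\Delta^{1/3}$ and $Q^{1/2}X\Delta^{1/3}$. Thus the exponent of the saving is multiplied by four for sharp sums, and by two for smooth sums.

Little is lost by the restriction $X\le p^{3/2}$. Expanding $K$ in Dirichlet characters and applying Vaughan's mean value theorem [V] gives
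$$\sum_{q\le X}K(q)\ll \big(Xp^{-1/2}+X^{3/4}p^{1/8}+X^{1/2}p^{1/2}\big)(\log pX)^4 .$$
This classical bound is trivial for $X\le p$, and it takes over from Theorem 1 at $X=p^{5/4}$. We do not use it.

The main new ingredient is the following estimate.

**Theorem 2.** *Let $U,V$ be smooth and supported in $[1/2,2]$, with $U^{(j)},V^{(j)}\ll_j1$. Let $M\ge1$, $1\le N_1\le N_2$ and $Y=MN_1N_2$. Suppose that $Y\ll p^{3/2}$ and $M^3\ll(p+Y)p^{-1/2}$. Then, uniformly in $\theta\in\mathbf R$,*
$$\sum_{m\sim M}\Big|\sum_{n,k}K(mnk)e(\theta mnk)U\Big(\frac n{N_1}\Big)V\Big(\frac k{N_2}\Big)\Big|\ll M^{1/4}\,Y^{1/2}(p+Y)^{1/4}p^{1/8+\varepsilon}.$$

For $Y\le p$ and $\theta=0$, applying [FKM1, Theorem 1.16] to each $m$ gives $M^{1/2}Y^{1/2}p^{3/8+\varepsilon}$. Theorem 2 gains a further factor $M^{1/4}$. Its proof uses no automorphic forms.

Theorem 1 saves a power of $p$ only for $X\ge p^{3/4+\varepsilon}$, as does (1.1), and I do not obtain a power saving below that point. We can, however, pass it in a weaker sense, by combining a recent estimate of Fouvry, Kowalski, Michel and Sawin [FKMS] with Harman's sieve. For $2/3<x\le3/4$ put
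$$c(x)=2\int_2^{1/(2x-1)}\frac{\log(t-1)}t\,dt .$$
Then $c(3/4)=0$, and $c(x)<2\int_2^3t^{-1}\log(t-1)\,dt=0.294\ldots$

**Theorem 3.** *Fix $x\in(2/3,3/4]$. Let $p\to\infty$ and $p^x\le X<p$.*

*(a) If $\mathcal F$ is geometrically irreducible, with bounded conductor and non-solvable geometric monodromy group, then*
$$\Big|\sum_{q\le X}K(q)\Big|\le\big(c(x)\|K\|_\infty+o(1)\big)\pi(X).$$
*In particular, the sum is $o(\pi(X))$ as soon as $X\ge p^{3/4-o(1)}$.*

*(b) Let $I\subset[-2,2]$ be a fixed interval and $\mu_{ST}$ the Sato–Tate measure. Then*
$$\#\{q\le X:\mathrm{Kl}_2(q;p)\in I\}\ge\big((1-c(x))\mu_{ST}(I)+o(1)\big)\pi(X).$$

So for $X\ge p^{2/3+\varepsilon}$, every interval receives at least 70% of its expected share of primes. Theorems 1 and 2 do not depend on [FKMS].

### 1.3. Method

Poisson summation in $k$ turns the sum in Theorem 2 into a sum of $\widehat K(h/mn)$ over lattice points $(h,n)$ in a parallelogram. For fixed $m$, this value depends only on the point $(h:n)\in\mathbf P^1(\mathbf F_p)$.

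We cover $\mathbf Z^2$ by its sublattices of prime index $\ell\asymp L$ and choose a reduced basis of each. This gives a bilinear form in Möbius transformations and points of $\mathbf P^1(\mathbf F_p)$. It is an elementary counterpart of the Hecke amplification in [FKM2], which goes back to Bykovskii.

The gain comes from making $m$ part of the Möbius transformation before applying Cauchy's inequality. We must then count diagonal terms. For this we use the theorem of [FKM1] that the Fourier–Möbius group of a non-exceptional sheaf contains few upper-triangular elements. Finally, uniformity in $\theta$ lets us treat sharp cutoffs at the cost of a logarithm.

## 2. Preliminaries

### 2.1. Input from algebraic geometry

Define $G:\mathbf P^1(\mathbf F_p)\to\mathbf C$ by
$$G(z)=\widehat K(z)=p^{-1/2}\sum_{y\in\mathbf F_p}K(y)e(yz/p)\quad(z\in\mathbf F_p),\qquad G(\infty)=0 .$$
Let $B\subset\mathrm{PGL}_2(\mathbf F_p)$ be the upper-triangular subgroup. Theorems 1 and 2 use only the following properties of $K$.

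**Proposition 4** (Fouvry–Kowalski–Michel). *There are a number $C\ge1$, bounded polynomially in the conductor of $\mathcal F$, and a subgroup $\Gamma\subset\mathrm{PGL}_2(\mathbf F_p)$ such that:*

- **(A1)** $|K|\le C$ *and* $|G|\le C$;
- **(A2)** $\big|\sum_{z\in\mathbf P^1(\mathbf F_p)}G(\rho z)\overline{G(z)}\big|\le C\sqrt p$ *for all* $\rho\in\mathrm{PGL}_2(\mathbf F_p)\setminus\Gamma$;
- **(A3)** $|\Gamma\cap B|\le C$.

Here $\Gamma$ is the group of $\mathbf F_p$-points of the Fourier–Möbius group. Properties (A1) and (A2) come from [FKM2, Proposition 8.2 and Corollary 9.2], and (A3) from [FKM1, Theorem 6.3].

That last theorem allows two degenerate alternatives. Either $p$ is bounded polynomially in the conductor, or $K$ is proportional to a delta function or an additive character, in which case $\sum|G|^2\le C^2$ by (A1). In both cases one takes $\Gamma$ trivial and enlarges $C$.

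In Sections 2–5, implied constants may depend polynomially on $C$. We may assume that $p$ is large.

### 2.2. Type II sums

Let $f$ be $p$-periodic with $|\sum_{y\bmod p}f(y)e(by/p)|\ll\sqrt p$ for all $b$. Fourier expansion gives, for every interval $I$ and every real $\beta$,
$$\sum_{n\in I}f(n)e(\beta n)\ll p^{-1/2}\sum_{b\bmod p}\min\big(|I|+1,\|\beta-b/p\|^{-1}\big)\ll\frac{|I|}{\sqrt p}+\sqrt p\log p.\tag{2.1}$$

The next lemma is [FKM1, Theorem 1.17] with an additive twist.

**Lemma 5.** *Let $1\le M<p$, $N\ge1$, $|\alpha_m|,|\beta_n|\le1$ and $\theta\in\mathbf R$. Then*
$$\sum_{m\le M}\sum_{n\le N}\alpha_m\beta_nK(mn)e(\theta mn)\ll MN\Big(\frac1M+\frac1{\sqrt p}+\frac{\sqrt p\log p}N\Big)^{1/2}.$$

*Proof.* By Cauchy's inequality, the square of the absolute value of the sum is at most
$$N\sum_{m_1,m_2\le M}\Big|\sum_{n\le N}K(m_1n)\overline{K(m_2n)}e(\theta(m_1-m_2)n)\Big|.$$
For $a\in\mathbf F_p^\times$ and $b\in\mathbf F_p$, Plancherel's formula gives
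$$\sum_yK(y)\overline{K(ay)}e(by/p)=\sum_zG(az+b)\overline{G(z)}.$$
By (A2) and (A3), this is $O(\sqrt p)$ for all $b$, unless $a$ lies in a set of at most $C$ elements. There are $O(M)$ pairs with $m_2/m_1$ in that set, and we bound them trivially. For the other pairs we use (2.1). ∎

### 2.3. Primitive vectors

A vector of $\mathbf Z^2$ is *primitive* if its coordinates are coprime. We write $\sum^*$ for a sum over primitive vectors.

**Lemma 6.** *Let $\Omega\subset\mathbf R^2$ be a bounded convex set containing $0$, and let $A\subset\mathbf Z^2$ be a sublattice of index $j$. Then $\Omega\cap A$ contains at most $2+2\,\mathrm{area}(\Omega)/j$ primitive vectors.*

*Proof.* If $\Omega\cap A$ lies on a line, it contains at most two primitive vectors. Otherwise, apply Pick's theorem for the lattice $A$ to the convex hull of $\Omega\cap A$. ∎

## 3. Amplification over sublattices

**Proposition 7.** *Let $1\le L,M,N<p/2$ and $H\ge1/p$ satisfy*
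$$HN\le pL,\qquad LH\le pN.\tag{3.1}$$
*Let $F$ be smooth and supported in $[-2,2]\times[1/2,2]$, with all partial derivatives of order $\le3$ bounded by $1$. Let $\vartheta_m$ be arbitrary real numbers, and put*
$$S_m=\sum_{h,n\in\mathbf Z}G\Big(\frac h{mn}\Big)F\Big(\frac{h-\vartheta_mn}H,\frac nN\Big),$$
*where $h/(mn)$ is computed in $\mathbf F_p$. Then*
$$\sum_{m\sim M}|S_m|\ll(\log p)^3(MHN)^{1/2}\Big(\frac pL\Big(1+\frac{MN}H\Big)+ML\sqrt p\Big)^{1/2}+MN+\frac{MHN}L .$$

*Proof.* We regard $v=(h,n)$ as a column vector. If $v\not\equiv0\pmod p$, write $[v]=h/n\in\mathbf P^1(\mathbf F_p)$. Put
$$g_m=\begin{pmatrix}1&\vartheta_m\\0&1\end{pmatrix}\begin{pmatrix}H&0\\0&N\end{pmatrix},\qquad\delta_m=\begin{pmatrix}1&0\\0&m\end{pmatrix},\qquad E=\Big(\frac{HN}L\Big)^{1/2}.$$
For integers $d\ge1$ put
$$f_{m,d}(v)=G(\delta_m[v])\,F(d\,g_m^{-1}v).$$
The second factor vanishes unless $0<dn\le2N<p$, and we set $f_{m,d}(v)=0$ when it vanishes. Extracting $d=\gcd(h,n)$ gives
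$$S_m=\sum_{d\le2N}\ {\sum_v}^*f_{m,d}(v).$$

The support of $f_{m,d}$ lies in $d^{-1}g_m[-2,2]^2$. By Lemma 6 the inner sum is $O(1+HN/d^2)$. Hence the terms with $d>E$ contribute $O(N+HN/E)=O(N+(HNL)^{1/2})$ to $S_m$.

**Step 1: the amplifier.** Let $\mathcal L$ be the set of primes in $[L,2L]$, so that $|\mathcal L|\gg L/\log p$.

For $\ell\in\mathcal L$ there are $\ell+1$ sublattices $A\subset\mathbf Z^2$ of index $\ell$. A primitive vector $v$ lies in exactly one of them. In each of the other $\ell$, the least positive multiple of $v$ is $\ell v$. Therefore, for any matrices $\gamma_A$ with $\gamma_A\mathbf Z^2=A$ and any finitely supported $f$,
$$\sum_A{\sum_w}^*f(\gamma_Aw)={\sum_v}^*f(v)+\ell\,{\sum_v}^*f(\ell v).\tag{3.2}$$
For $f=f_{m,d}$, the last term is $O(L+HN/(Ld^2))$ by Lemma 6. Its sum over $d\le E$ is $O((HNL)^{1/2}+HN/L)$.

Let $\mathcal I$ be the set of triples $i=(m,\ell,A)$ with $m\sim M$, $\ell\in\mathcal L$ and $[\mathbf Z^2:A]=\ell$. Then $|\mathcal I|\ll ML^2$. Choose $|\alpha_m|=1$ with $\alpha_mS_m=|S_m|$. Averaging (3.2) over $\ell$ gives
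$$\sum_{m\sim M}|S_m|=\frac1{|\mathcal L|}\sum_{d\le E}\sum_{i\in\mathcal I}\alpha_m{\sum_w}^*f_{m,d}(\gamma_iw)+O\Big(MN+M(HNL)^{1/2}+\frac{MHN}L\Big).\tag{3.3}$$
Here $\gamma_i$ is any basis matrix of $A$, and it may depend on $m$.

**Step 2: choice of bases.** The lattice $g_m^{-1}A$ has covolume $\ell/(HN)\asymp E^{-2}$. Choose a positively oriented reduced basis $b_1,b_2$ of it, so that $|b_1|\le|b_2|$ and $|b_1||b_2|\asymp E^{-2}$. Set $\gamma_i=g_m(b_1\,|\,b_2)$. This is an integer matrix of determinant $\ell$.

We have $p^{-2}\le\min(1/H,1/N)\le|b_1|\ll1/E\le p$. So we can partition $\mathcal I$ into $O(\log p)$ classes $\mathcal I_\lambda$, on each of which $\lambda\le|b_1|<2\lambda$. For $i\in\mathcal I_\lambda$ we then have
$$\gamma_i=g_m\kappa_i\,a,\qquad a=\mathrm{diag}(\lambda,\lambda^{-1}E^{-2}),\tag{3.4}$$
where $\kappa_i$ has entries $O(1)$ and determinant $\ell/L\in[1,2]$. In particular $\kappa_i^{-1}$ also has entries $O(1)$. The matrix $a$ is the same for the whole class.

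**Step 3: Cauchy's inequality.** Fix $\lambda$ and $d\le E$. Let $\pi_i$ be the image of $\delta_m\gamma_i$ in $\mathrm{PGL}_2(\mathbf F_p)$; it is defined because $m,\ell<p$. We must bound
$$T=\sum_{i\in\mathcal I_\lambda}\alpha_m{\sum_w}^*G(\pi_i[w])\,F(\kappa_i\,d\,aw).$$

Only vectors in the ellipse $|d\,aw|\le c_0$ contribute, where $c_0$ is an absolute constant. Let $\mathcal W$ be the set of primitive vectors in this ellipse. The ellipse has area $\asymp E^2/d^2$, and $1\le E^2/d^2\le p$ by (3.1). Lemma 6 gives $|\mathcal W|\ll E^2/d^2$. It also shows that the fibres of $w\mapsto[w]$ on $\mathcal W$ have size $O(1)$, since each fibre lies in a lattice of index $p$.

By Fourier inversion, $F(\kappa_iy)=\int_{\mathbf R^2}c_i(\xi)e(\xi\cdot y)\,d\xi$, with $c_i(\xi)\ll(1+|\xi|)^{-3}$ uniformly in $i$. This separates $i$ from $w$. Hence, for some coefficients $|\beta_i|\le1$,
$$T\ll\sum_{w\in\mathcal W}\Big|\sum_{i\in\mathcal I_\lambda}\beta_iG(\pi_i[w])\Big|\ll\frac Ed\Big(\sum_{z\in\mathbf P^1(\mathbf F_p)}\Big|\sum_{i\in\mathcal I_\lambda}\beta_iG(\pi_iz)\Big|^2\Big)^{1/2}.$$
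Expanding the square and using (A1) and (A2), we get
$$T\ll\frac Ed\big(pR+M^2L^4\sqrt p\big)^{1/2},\qquad R=\#\{(i,i')\in\mathcal I_\lambda^2:\pi_{i'}\pi_i^{-1}\in\Gamma\}.\tag{3.5}$$

**Step 4: the diagonal.** We claim that
$$R\ll ML^2(1+MN/H).\tag{3.6}$$
Let $i=(m,\ell,A)$ and $i'=(m',\ell',A')$ be a pair counted by $R$. Consider the integer matrix
$$\sigma=\ell\,\gamma_{i'}\gamma_i^{-1}=\begin{pmatrix}r&s\\t&u\end{pmatrix}.$$
It satisfies $\det\sigma=\ell\ell'$ and $\sigma A=\ell A'$.

By (3.4), $g_{m'}^{-1}\sigma g_m=\ell\kappa_{i'}\kappa_i^{-1}$ has entries $O(L)$. Writing $\vartheta=\vartheta_m$ and $\vartheta'=\vartheta_{m'}$, this says
$$t\ll\frac{LN}H,\qquad u+\vartheta t\ll L,\qquad r-\vartheta't\ll L,\qquad s+\vartheta r-\vartheta'(u+\vartheta t)\ll\frac{LH}N.\tag{3.7}$$
Moreover, the element $\pi_{i'}\pi_i^{-1}\in\Gamma$ is represented by
$$\begin{pmatrix}mr&s\\mm't&m'u\end{pmatrix}.\tag{3.8}$$
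We make two observations.

*(i) Given $m,m',t,u$, there are $O(1)$ possible $\sigma$.* The bottom row of (3.8) is given. If $\rho_1,\rho_2\in\Gamma$ have representatives with the same bottom row, then $\rho_1\rho_2^{-1}\in\Gamma\cap B$. So by (A3) there are at most $C$ possible classes of (3.8) in $\mathrm{PGL}_2(\mathbf F_p)$. The bottom row fixes the scalar, so there are at most $C$ possibilities for $(r,s)$ modulo $p$. By (3.7) and (3.1), $r$ lies in a given interval of length $O(p)$, and so does $s$ once $r$ is fixed.

*(ii) Given $m,m',\sigma$, there are $O(1)$ pairs $(i,i')$ with $\ell\nmid\sigma$, and $O(L)$ pairs with $\ell\mid\sigma$. In the second case $\ell'=\ell$.* Indeed, $\det\sigma$ determines $\ell,\ell'$ up to order, and $A$ determines $A'=\ell^{-1}\sigma A$. If $\ell\nmid\sigma$, then $\{v:\sigma v\equiv0\bmod\ell\}$ is a proper sublattice of $\mathbf Z^2$ containing $A$, so it equals $A$. If $\ell\mid\sigma$, then $\ell^2\mid\ell\ell'$, and there are at most $\ell+1$ choices for $A$.

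We now distinguish three cases.

- *$t\ne0$ and $\ell\nmid\sigma$.* By (3.7) there are $O(M^2\cdot(LN/H)\cdot L)$ choices of $(m,m',t,u)$. By (i) and (ii) they give $O(M^2L^2N/H)$ pairs.

- *$t\neq0$ and $\ell\mid\sigma$.* There are $O(M^2L)$ choices of $(m,m',\ell)$. Since $t\ne 0$ and $u$ are multiples of $\ell$, (3.7) leaves $O(N/H)$ choices of $(t,u)$. By (i) and (ii) we again get $O(M^2L^2N/H)$ pairs.

- *$t=0$.* Fix $(m,\ell,\ell')$. As $ru=\ell\ell'$, there are $O(1)$ choices of $(r,u)$. The class of (3.8) lies in $\Gamma\cap B$, so $mr/(m'u)$ takes at most $C$ values modulo $p$. This leaves $O(1)$ choices for $m'<p$, and then $O(1)$ for $\sigma$ by (i). By (ii) we get $O(ML^2)$ pairs with $\ell\nmid\sigma$, and $O(ML\cdot L)$ pairs with $\ell\mid\sigma$.

This proves (3.6).

**Step 5: conclusion.** Insert (3.6) in (3.5), and sum over $d\le E$ and over $\lambda$. The main term of (3.3) is
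$$\ll\frac{(\log p)^3}L\Big(\frac{HN}L\Big)^{1/2}\Big(pML^2\Big(1+\frac{MN}H\Big)+M^2L^4\sqrt p\Big)^{1/2}.$$
This is the first term of the asserted bound. It also absorbs the error $M(HNL)^{1/2}$ in (3.3). ∎

## 4. Proof of Theorem 2

We may take $\varepsilon$ small. Put $L=(p+Y)^{1/2}M^{-1/2}p^{-1/4}$, so that
$$\frac{p+Y}L=ML\sqrt p .$$
The bound to be proved is $p^\varepsilon(YML\sqrt p)^{1/2}$. The trivial bound is $O(Y)$, so we may assume that
$$Y\ge ML\sqrt p.\tag{4.1}$$
The hypothesis on $M$ says that $M\ll L$. Hence $L^3\gg L^2M\ge\sqrt p$, and so $p^{1/6}\ll L\ll p^{1/2}$. Also $N_1\le Y^{1/2}\ll p^{3/4}$. In particular $p\nmid mn$ throughout the sum.

Write $\widehat V(\xi)=\int V(y)e(-y\xi)\,dy$ and $\vartheta_m=p\theta m$. Poisson summation gives
$$\sum_kK(mnk)e(\theta mnk)V\Big(\frac k{N_2}\Big)=\frac{N_2}{\sqrt p}\sum_{h\in\mathbf Z}G\Big(\frac h{mn}\Big)\widehat V\Big(\frac{N_2(h-\vartheta_mn)}p\Big).$$

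Let $H=p^{1+\varepsilon}/N_2$. Fix a smooth function $\omega$ supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. By the rapid decay of $\widehat V$, we may insert the factor $\omega((h-\vartheta_mn)/H)$ with a total error $O(1)$.

We now have the sums of Proposition 7, with $N=N_1$ and
$$F(y_1,y_2)=\omega(y_1)\widehat V(p^\varepsilon y_1)U(y_2).$$
The derivatives of $F$ of order $\le3$ are $O(p^{3\varepsilon})$, so normalizing $F$ costs this factor. Clearly $H\ge1/p$. The conditions (3.1) hold because
$$HN_1\le p^{1+\varepsilon}\le pL,\qquad\frac{LH}{N_1}=\frac{p^{1+\varepsilon}ML}Y\le p^{1/2+\varepsilon},$$
where we used $N_1\le N_2$ and (4.1). Finally, $MN_1/H\le Y/p$.

After multiplying by $N_2/\sqrt p$, Proposition 7 bounds the sum in Theorem 2 by
$$\ll p^{5\varepsilon}\bigg(Y^{1/2}\Big(\frac{p+Y}L+ML\sqrt p\Big)^{1/2}+\frac Y{\sqrt p}+\frac{MN_1\sqrt p}L\bigg).$$
The first term in the bracket has the required size $(Y(p+Y)/L)^{1/2}$. The second is smaller, because $L\le p$. The third is $O((Yp/L)^{1/2})$, because $MN_1\le(MY)^{1/2}$ and $M\ll L$. Renaming $\varepsilon$ completes the proof. ∎

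## 5. Proof of Theorem 1

Put
$$\Phi(X)=X^{2/3}(p+X)^{1/6}p^{1/12}.$$
This function is increasing, and $\Phi(X)\ge X^{5/6}$. We may assume that $X$ is large. Proper prime powers are negligible. By partial summation, the first assertion therefore follows if we prove
$$\sum_{n\le X}f(n)K(n)e(\theta n)\ll p^\varepsilon\Phi(X)\qquad\text{for } f=\Lambda\text{ and }f=\mu.\tag{5.1}$$

**Decomposition.** For $n\le X$, Heath-Brown's identity [HB] reads
$$\Lambda(n)=\sum_{j=1}^4(-1)^{j-1}\binom4j\sum_{\substack{m_1\cdots m_jn_1\cdots n_j=n\\m_1,\dots,m_j\le X^{1/4}}}\mu(m_1)\cdots\mu(m_j)\log n_1 .$$
The same formula holds for $\mu(n)$ after deleting the variable $n_1$ and the factor $\log n_1$.

To each variable we apply a smooth partition of unity $1=\sum_{\nu\ge0}\Psi(y/2^\nu)$, valid for $y\ge1$, with $\Psi$ supported in $[1/2,2]$. We keep only the boxes containing a point whose product is at most $X$. We then remove the condition $n\le X$ by the formula
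$$\mathbf 1_{1\le n\le X}=\int_0^1e(\beta n)\sum_{1\le j\le X}e(-\beta j)\,d\beta\qquad(n\in\mathbf Z).\tag{5.2}$$
The kernel has $L^1$-norm $O(\log X)$, and $\theta$ is replaced by $\theta+\beta$.

It remains to bound, uniformly in $\theta$, each of $O((\log X)^8)$ sums
$$\Sigma=\sum_{y_1,\dots,y_s}a_1(y_1)\cdots a_s(y_s)K(y_1\cdots y_s)e(\theta y_1\cdots y_s),\qquad s\le8.$$
After removing a factor $\log X$, each $a_j$ is bounded and supported in $[P_j/2,2P_j]$, where $P_j\ge1$ and $Y:=P_1\cdots P_s\ll X$. If $P_j>2X^{1/4}$, then $a_j(y)=V_j(y/P_j)$ with $V_j$ smooth as in Theorem 2.

Define
$$D=\Big(\frac{Y^2}{(p+Y)\sqrt p}\Big)^{1/3},\qquad D'=\frac Y{D\sqrt p}=\Big(\frac{Y(p+Y)}p\Big)^{1/3}.$$
Directly from these definitions,
$$\Phi(Y)=YD^{-1/2},\qquad D^2\le D',\qquad Y^{1/3}\le D'\ll p^{2/3},\qquad D\ll p^{1/3}.$$
Trivially $\Sigma\ll Y$, so we may assume that $D>1$ and $Y\ge X^{5/6}$. Then $D'\ge X^{5/18}>2X^{1/4}$. We show that $\Sigma\ll p^\varepsilon YD^{-1/2}$, using a case distinction like that of [BFKMM, §5].

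**Case 1: some subproduct $M$ of the $P_j$ lies in $[D,D']$.** Group the variables accordingly. Lemma 5 and the divisor bound give
$$\Sigma\ll p^\varepsilon Y\Big(\frac1D+\frac1{\sqrt p}+\frac{D'\sqrt p}Y\Big)^{1/2}\ll p^\varepsilon YD^{-1/2}.$$

**Case 2: no subproduct lies in $[D,D']$.** Let $M_0$ be the product of all the $P_j$ that are less than $D$. Then $M_0<D$. Otherwise, multiplying these $P_j$ one at a time would produce a subproduct in $[D,D^2]\subset[D,D']$.

Every other $P_j$ exceeds $D'\ge Y^{1/3}$. So there are at most two of them, and they carry smooth weights. If there are fewer than two, we add dummy variables with weight $\Psi(y)$, which forces $y=1$.

Combine the small variables into one variable $m\asymp M_0$, whose coefficient is $O(p^\varepsilon)$, and split it into $O(1)$ dyadic ranges. Since $M_0^3<D^3\le Yp^{-1/2}$, Theorem 2 applies. It gives
$$\Sigma\ll p^{2\varepsilon}D^{1/4}Y^{1/2}(p+Y)^{1/4}p^{1/8}=p^{2\varepsilon}YD^{-1/2}.$$
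Since $\Phi(Y)\ll\Phi(X)$, this proves (5.1).

**Smooth weights.** By Fourier inversion,
$$\sum_qK(q)V(q/X)=\int\widehat V(\xi)\sum_{q\le2X}K(q)e(\xi q/X)\,d\xi .$$
By Cauchy's inequality and Plancherel's formula,
$$\|\widehat V\|_1\ll Q^{1/2}\|V\|_2+Q^{-1/2}\|V'\|_2\ll Q^{1/2}.$$
The second assertion therefore follows from the first. ∎

## 6. Proof of Theorem 3

Let $\mathcal F$ be as in part (a). It is irreducible of rank at least $2$, hence non-exceptional. We use the following result.

**Proposition 8** ([FKMS, Theorem 1.3(1)]). *Let $l\ge2$, $M$ and $N$ be positive integers with $M<p$ and $10p^{1/l}\le N\le p^{1/2+1/(2l)}$. Then*
$$\sum_{m\le M}\Big|\sum_{n\sim N}K(mn)\Big|\ll p^\varepsilon MN\Big(\frac{p^{1+3/(2l)}}{MN^2}\Big)^{1/(2l)}.$$

The implied constant depends on $\varepsilon$, $l$ and the complexity of $\mathcal F$. The complexity is bounded in terms of the conductor [SFFK, §7].

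Fix $\nu$ with $1/4<\nu<1-1/(2x)$; in particular $\nu<1/3$. Fix $\eta>0$ with $2\eta<\nu$ and $x(3/2-3\eta)>1$. Below, $\delta$ denotes a positive constant depending only on $x,\nu,\eta$, which may decrease from line to line.

**Step 1: a Type I bound.** We claim that
$$\sum_{m\le X^{1/2+\eta}}\Big|\sum_{n\le X/m}K(mn)\Big|\ll X^{1-\delta}.\tag{6.1}$$

First let $M\le X^{1/2+\eta}$ and $N\le X/M$ be positive integers. We show that
$$\sum_{m\le M}\Big|\sum_{n\sim N}K(mn)\Big|\ll X^{1-\delta}.\tag{6.2}$$
This is trivial if $MN\le X^{1-\eta}$. Otherwise $N\ge X^{1/2-2\eta}$ and $MN^2\ge p^{x(3/2-3\eta)}$. Fix $l$ large. Then (6.2) follows from Proposition 8 if $N\le p^{1/2+1/(2l)}$, and from (2.1) and (A1) for larger $N$.

An initial segment $[1,N]$ is a disjoint union of $O(\log X)$ ranges $n\sim N'$ with $N'$ integral, together with $O(\log X)$ single points. So (6.2) also holds with $n\le N$ in place of $n\sim N$, say with exponent $1-\delta_1$.

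Now put $\tau=X^{-\delta_1/2}$, and cut the range of $m$ in (6.1) into $O(\tau^{-1}\log X)$ intervals $(M/(1+\tau),M]$. On each interval replace $X/m$ by $X/M$. The total error is $O(\tau X\log X+X^{1/2+\eta})$, and (6.1) follows.

**Step 2: the sieve.** This step follows Harman's method [Ha]. Let $z=X^\nu$, and let $P(z)$ be the product of the primes below $z$. Put $b_1=1$, put $b_r=-1$ for primes $r\in[z,X^{1/2}]$, and put $b_r=0$ otherwise. Define
$$W(n)=\sum_{rk=n}b_r\mathbf 1_{(k,P(z))=1}=\sum_{\substack{rdk=n\\d\mid P(z)}}b_r\,\mu(d).$$
We claim that
$$\sum_{n\le X}W(n)K(n)\ll X^{1-\delta}.\tag{6.3}$$
The terms with $d\le X^\eta$ are covered by (6.1) and the divisor bound.

Let $P^-$ and $P^+$ denote the least and greatest prime factor, with $P^+(1)=1$. A divisor $d>X^\eta$ of $P(z)$ factors uniquely as $d=d_1d_2$ with
$$d_1>X^\eta\ge d_1/P^-(d_1),\qquad P^+(d_2)<P^-(d_1).$$
If $d_1$ is prime, then $d_1<z$. If not, then $P^-(d_1)\le X^\eta$, so $d_1\le X^{2\eta}<z$.

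Localize $d_1\sim M$, so that $rd_2k\le X/M$. Use (5.2) to detect the two conditions $1\le P^-(d_1)-P^+(d_2)\le X$ and $rd_1d_2k\le X$. This costs $O((\log X)^2)$ and leaves a bilinear form in $d_1$ and $rd_2k$ with divisor-bounded coefficients. By Lemma 5 it is
$$\ll X^{1+\varepsilon}\big(X^{-\eta}+p^{-1/2}+p^{1/2}X^{\nu-1}\big)^{1/2}.$$
Since $x(1-\nu)>1/2$, this proves (6.3).

**Step 3: the values of $W$.** The function $W$ vanishes on integers with a prime factor below $z$. Since $z^4>X$, every other $n\le X$ has at most three prime factors. We have:

- $W(n)=1$ if $n>X^{1/2}$ is prime;
- $W(n)=0$ if $n$ is a product of two primes $\ge z$, one of which exceeds $X^{1/2}$;
- $W(n)=-2$ if $n$ is a product of three distinct primes $\ge z$, because each of them is at most $X^{1-2\nu}<X^{1/2}$.

The remaining $n$ number $O(\pi(X^{1/2})^2+X/z)=o(\pi(X))$, and $W$ is bounded on them.

Let $\mathcal E$ be the set of $n\le X$ of the third kind. Then (6.3) gives
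$$\sum_{q\le X}K(q)-2\sum_{n\in\mathcal E}K(n)=o(\pi(X)).\tag{6.4}$$
By the prime number theorem,
$$\frac{2|\mathcal E|}{\pi(X)}\longrightarrow2\int_\nu^{1/3}\int_\alpha^{(1-\alpha)/2}\frac{d\beta\,d\alpha}{\alpha\beta(1-\alpha-\beta)}=2\int_2^{1/\nu-1}\frac{\log(t-1)}t\,dt=:c_\nu .$$
As $\nu\to1-1/(2x)$ we have $c_\nu\to c(x)$. This proves the inequality in (a). The last assertion of (a) follows because $c(x)\to0$ as $x\to3/4$.

**Step 4: Kloosterman sums.** The Kloosterman sheaf $\mathcal K\ell_2$ has geometric monodromy group $\mathrm{SL}_2$ by Katz [Ka]. So (6.4) applies to $\mathrm{Sym}^k\mathcal K\ell_2$ for every fixed $k\ge1$. Consider the signed measures
$$\frac1{\pi(X)}\Big(\sum_{q\le X}\delta_{\mathrm{Kl}_2(q;p)}-2\sum_{n\in\mathcal E}\delta_{\mathrm{Kl}_2(n;p)}\Big)$$
on $[-2,2]$, where $\delta_y$ is the point mass at $y$. They have bounded total variation, and their total mass tends to $1-c_\nu$. By (6.4), their integrals against the non-trivial irreducible characters of $\mathrm{SU}(2)$ tend to $0$. Hence they converge weakly to $(1-c_\nu)\mu_{ST}$.

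Test against continuous functions $0\le\varphi\le\mathbf 1_I$ and discard the contribution of $\mathcal E$, which is non-positive. Letting $\int\varphi\,d\mu_{ST}\to\mu_{ST}(I)$ and $\nu\to1-1/(2x)$ proves (b). ∎

## References

[BFKMM] V. Blomer, É. Fouvry, E. Kowalski, Ph. Michel, D. Milićević, *Some applications of smooth bilinear forms with Kloosterman sums*, Proc. Steklov Inst. Math. 296 (2017); arXiv:1604.07664.

[B] J. Bourgain, *More on the sum-product phenomenon in prime fields and its applications*, Int. J. Number Theory 1 (2005).

[FKM1] É. Fouvry, E. Kowalski, Ph. Michel, *Algebraic trace functions over the primes*, Duke Math. J. 163 (2014), 1683–1736; arXiv:1211.6043.

[FKM2] É. Fouvry, E. Kowalski, Ph. Michel, *Algebraic twists of modular forms and Hecke orbits*, Geom. Funct. Anal. 25 (2015), 580–657; arXiv:1207.0617.

[FKMS] É. Fouvry, E. Kowalski, Ph. Michel, W. Sawin, *Bilinear forms with trace functions*, arXiv:2511.09459 (revised version, for non-solvable sheaves).

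[FM] É. Fouvry, Ph. Michel, *Sur certaines sommes d'exponentielles sur les nombres premiers*, Ann. Sci. École Norm. Sup. 31 (1998).

[G] M. Z. Garaev, *Estimation of Kloosterman sums with primes and its application*, Math. Notes 88 (2010).

[Ha] G. Harman, *Prime-Detecting Sieves*, Princeton University Press, 2007.

[HB] D. R. Heath-Brown, *Prime numbers in short intervals and a generalized Vaughan identity*, Canad. J. Math. 34 (1982), 1365–1377.

[Kar] A. A. Karatsuba, *Sums of characters over prime numbers*, Izv. Akad. Nauk SSSR Ser. Mat. 34 (1970).

[Ka] N. M. Katz, *Gauss Sums, Kloosterman Sums, and Monodromy Groups*, Princeton University Press, 1988.

[KS] M. A. Korolev, I. E. Shparlinski, *Sums of algebraic trace functions twisted by arithmetic functions*, arXiv:1804.01337.

[LZ] H. Li, M. Zhong, *Quantitative three-point oscillations of Kloosterman sums with semiprime moduli*, arXiv:2612.05087.

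[SFFK] W. Sawin, A. Forey, J. Fresán, E. Kowalski, *Quantitative sheaf theory*, J. Amer. Math. Soc. 36 (2023).

[V] R. C. Vaughan, *Mean value theorems in prime number theory*, J. London Math. Soc. (2) 10 (1975), 153–162.
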